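\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb F}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sU}{\mathsf U}
\newcommand{\sX}{\mathsf X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\nor}[1]{\lVert #1\rVert}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\des}{des}
\DeclareMathOperator{\odes}{odes}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\rk}{rk}
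\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[High-degree uniformity of M\"obius and the primes]{High-degree uniformity of the M\"obius function and the primes over $\Fq[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be odd. We show that the correlation of the M\"obius function on the monic polynomials of degree $n$ over $\Fq$ with any polynomial phase of degree $d$ in the coefficients is $O_q(d\exp(-c(n/d^2)^{1/4}))$. This gives a saving $\exp(-n^{c'})$ for all degrees up to $n^{1/2-\epsilon}$, with no relation assumed between $d$ and the characteristic, and a prime number theorem on arbitrary hypersurfaces of such degrees. We also show that a hypersurface of degree up to a small power of $n$ contains almost the same proportion of the irreducible polynomials as of the polynomials of any other factorisation type with large parts. The proof cuts Frobenius orbits into arcs, reconnects the arcs in many ways, and compares the resulting point counts by a rank argument in characteristic $p$. It uses neither Weyl differencing nor the Riemann hypothesis.
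\end{abstract}

\maketitle

\section{Introduction}

Throughout, $q$ is a fixed power of an odd prime $p$. We write $A_n$ for the set of monic polynomials $f=t^n+\sum_{i<n}x_it^i$ in $\Fq[t]$, and $\mu$ and $\Lambda$ for the M\"obius and von Mangoldt functions. The M\"obius randomness principle predicts that $\mu$ is nearly orthogonal to any function with a simple description. Here the natural measure of simplicity is the degree in the coefficients. One therefore asks for cancellation in
\begin{equation}\label{eq:avg}
\frac1{q^n}\sum_{f\in A_n}\mu(f)\chi(Q(f)),
\end{equation}
where $\chi$ is an additive character of $\Fq$ and $Q\in\Fq[x_0,\dots,x_{n-1}]$ has degree $d$. For applications to the primes, whose density is $1/n$, the saving has to be more than a factor $n$.

Bienvenu and L\^e \cite{BL} and Porritt \cite{Por} obtained a power saving for $d=1$, and \cite{BL} contains the bound $q^{-n^c}$ for $d=2$. Meilin \cite{Mei} extended the latter to $d<p/2$, with $c$ depending on $d$. Mili\'cevi\'c and Ran\dj elovi\'c \cite{MR} then proved a power saving for each $d<p$. Over a given field, all these results concern bounded degree. For $d\ge2$ they rest on Vaughan's identity and repeated differencing, which loses a factor exponential in $d$ in the exponent. Even apart from the characteristic, this approach stops at degrees of order $\log n$.

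Our first result goes up to almost $\sqrt n$.

\begin{theorem}\label{thm:mu}
There is $c=c(q)>0$ such that for all $n,d\ge1$, every $Q\in\Fq[x_0,\dots,x_{n-1}]$ of degree at most $d$ and every $F:\Fq\to\C$ with $|F|\le1$,
\[
\frac1{q^n}\sum_{f\in A_n}\mu(f)F(Q(f))\ll_q d\exp\bigl(-c(n/d^2)^{1/4}\bigr).
\]
\end{theorem}

Thus \eqref{eq:avg} is $O_{q,\epsilon}(\exp(-n^{\epsilon/3}))$ whenever $d\le n^{1/2-\epsilon}$. Summing over degrees and leading coefficients gives the same bound, with a smaller $c$, for the average over $\deg f<n$ considered in \cite{BL}. The saving is ample for counting primes. Put
\[
\Lambda^\sharp_D(f)=\sum_{a\mid f,\ \deg a<D}\mu(a)\deg(f/a),
\]
where $a$ runs over monic divisors.

\begin{corollary}\label{cor:pnt}
In the setting of Theorem \ref{thm:mu}, for $1\le D\le n$,
\[
\frac1{q^n}\sum_{f\in A_n}\bigl(\Lambda(f)-\Lambda^\sharp_D(f)\bigr)F(Q(f))\ll_q n^2d\exp\bigl(-c(D/d^2)^{1/4}\bigr).
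\]
\end{corollary}

So the distribution of $Q$ on the primes is determined by its distribution on the multiples of polynomials of degree a little over $d^2$. For example, if all Fourier coefficients of $\chi(Q)$ on $\Fq^n$ have modulus at most $q^{-2D}$, then the average of $\Lambda_D^\sharp\,\chi(Q)$ is $O(nq^{-D})$, and the corollary bounds the average of $\Lambda\,\chi(Q)$.

Our second theorem says that $Q$ cannot see the degrees of the large prime factors of $f$ at all. For a partition $\tau$ of $n$, let $A_\tau$ be the set of $f\in A_n$ whose irreducible factors, counted with multiplicity, have the parts of $\tau$ as their degrees. In particular $A_{(n)}$ is the set of primes of degree $n$. The symbol $\E$ denotes an average.

\begin{theorem}\label{thm:types}
Let $\kappa=1/110$. Suppose that all parts of the partition $\tau$ of $n$ are at least $w\ge1$, that $\deg Q\le w^\kappa$, and that $|F|\le1$. Then
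\[
\E_{f\in A_\tau}F(Q(f))=\E_{f\in A_{(n)}}F(Q(f))+O_q\bigl(n\exp(-w^\kappa)\bigr).
\]
\end{theorem}

Averaging over $\tau$ confirms Cram\'er's model on every hypersurface of degree at most $w^\kappa$, where $w\le n$. Up to the stated error, the hypersurface has the same density among the primes as among the polynomials with no prime factor of degree less than $w$. Taking $\tau$ with two parts shows that it also has the same density among products of two large primes. Nothing is assumed about its rank or its singularities. We have not optimised $\kappa$. It cannot exceed $1$, because the number of distinct prime factors of degree $w$, taken modulo $p$, is a polynomial of degree at most $(q-1)w$.

Over the integers, Kalai asked whether $\mu$ is orthogonal to polynomials of polylogarithmic degree in the digits, and to bounded-depth circuits with $\mathrm{MOD}_p$ gates. These conjectures are recorded in \cite{KKV}, and Green \cite{Gre} settled the case without modular gates. We obtain a strong form of their analogue over $\Fq[t]$, where $p$ is the characteristic.

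\begin{corollary}\label{cor:circ}
For every $h\ge1$ there is $c_h>0$ with the following property. Let $\Gamma:A_n\to\{0,1\}$ be computed from the bits $1_{x_i=a}$ by a circuit of depth $h$ with at most $\exp(n^{c_h})$ gates of types $\mathrm{AND}$, $\mathrm{OR}$, $\mathrm{NOT}$ and $\mathrm{MOD}_p$, of unbounded fan-in. If all parts of $\tau$ are at least $\sqrt n$, then
\[
\bigl|\E_{f\in A_n}\mu(f)\Gamma(f)\bigr|+\bigl|\E_{f\in A_\tau}\Gamma(f)-\E_{f\in A_{(n)}}\Gamma(f)\bigr|\ll_{q,h}\exp(-n^{c_h}).
\]
\end{corollary}

There are two limitations. For fixed $d<p$, the power saving of \cite{MR} is stronger than Theorem \ref{thm:mu}. Also, our proof needs the sign character to be nontrivial modulo $p$, and we prove nothing in characteristic $2$.

We now describe the method. The M\"obius function is, up to the factor $(-1)^n$, the sign of Frobenius acting on the roots. We cut the Frobenius orbits into long arcs $\theta_i,\theta_i^q,\dots,\theta_i^{q^{n_i-1}}$. Each way of reconnecting the arcs is a system of equations $\theta_i^{q^{n_i}}=\theta_{\sigma(i)}$, for a permutation $\sigma$. On the solutions, $Q$ behaves like a polynomial of degree $O(d)$ in each of the variables $\theta_{\sigma(i)}$. The sign of a permutation of $K$ letters is far from any such polynomial once $K$ is a large multiple of $d^2$. We make this precise through ranks of multiplication operators, and we use many groups of arcs at once to get an exponentially small error.

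Proving correlation bounds by counting dimensions is Smolensky's method \cite{Smo}. Kopparty \cite{Kop} adapted it to multiplicative characters of $\F_{2^n}$. Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV} recently discovered that it gives exponentially small bounds for a product of hard functions on disjoint blocks, and we owe that idea to them. Their theorem concerns the Boolean cube and requires an exact interpolation property that we do not have, so we prove a different amplification statement. The monomials used to study the sign character are those of Garsia and Stanton \cite{GS}.

Section \ref{sec:prelim} contains notation, a restatement of the problem in terms of permutations, and some linear algebra. Section \ref{sec:sign} treats the sign character, and Section \ref{sec:exp} compares the reconnected systems. Theorem \ref{thm:mu} and Corollary \ref{cor:pnt} are proved in Section \ref{sec:cut}, and Theorem \ref{thm:types} and Corollary \ref{cor:circ} in Section \ref{sec:types}.

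\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and basic facts}
Implied constants, and the positive constant $c$, may depend on $q$. The value of $c$ may change from line to line. We write $[K]=\{1,\dots,K\}$ and $e_p(x)=e^{2\pi ix/p}$.

Let $M$ be the monoid of monic polynomials. We regard a complex measure on $A_n$ as an element $\nu=\sum_f\nu(f)[f]$ of the monoid algebra $\C[M]$. The product of two probability measures is then the law of the product of two independent polynomials. We put $\nu(g)=\sum_f\nu(f)g(f)$ and $\nor\nu_1=\sum_f|\nu(f)|$.

A \emph{test of degree $d$} is a function $g:A_n\to\{0,1\}$ that agrees with a polynomial over $\Fq$ of degree at most $d$ in the coefficients. With $d$ understood, let
\[
\nor\nu=\max\{|\nu(g)|: g\text{ a test of degree }d\}.
\]
For fixed monic $a$, the coefficients of $af$ are affine functions of those of $f$. Hence $f\mapsto g(af)$ is a test of degree $d$ whenever $g$ is, and
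\begin{equation}\label{eq:ideal}
\nor{\nu\nu'}\le\nor\nu\,\nor{\nu'}_1 .
\end{equation}
The indicator of $Q=a$ is $1-(Q-a)^{q-1}$. So $F(Q)$ is a combination of $q$ tests of degree $(q-1)\deg Q$, with coefficients of modulus at most $1$, and it is enough to work with tests.

\subsection{Frobenius orbits and permutations}
For $m\ge1$ let
\[
c_m(\theta)=\prod_{i=0}^{m-1}\bigl(t-\theta^{q^i}\bigr).
\]
Each coefficient of $c_m(\theta)$ has degree less than $q^m$ in $\theta$. Define
\[
\sU_n=q^{-n}\sum_{f\in A_n}[f],\qquad \sM_n=q^{-n}\sum_{f\in A_n}\mu(f)[f],\qquad \sP_n=q^{-n}\sum_{f\in A_n}\Lambda(f)[f].
\]
Then $\sP_m$ is the law of $c_m(\theta)$ for uniform $\theta\in\F_{q^m}$. The Euler product gives the identity of formal series
\begin{equation}\label{eq:euler}
\sM(u):=\sum_{n\ge0}\sM_nu^n=\exp\Bigl(-\sum_{m\ge1}\frac{\sP_mu^m}m\Bigr).
\end{equation}

A \emph{weighted set} is a finite set $\Omega$ whose points carry positive integer weights. For $\pi\in\Sym(\Omega)$, let $\cyc\pi$ be the number of cycles. Let $\sP_\pi$ be the product, over the cycles of $\pi$, of the measures $\sP_m$, where $m$ is the total weight of the cycle. Put
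\[
\sM_\Omega=\E_{\pi\in\Sym(\Omega)}(-1)^{\cyc\pi}\,\sP_\pi .
\]
By \eqref{eq:euler} and the exponential formula, $\sM_\Omega=\sM_n$ when $\Omega$ consists of $n$ points of weight $1$. Both of our theorems will come from the following estimate.

\begin{proposition}\label{prop:main}
For every weighted set $\Omega$ with $n\ge1$ points and every $d\ge1$,
\[
\nor{\sM_\Omega}\ll\varepsilon(n):=d\exp\bigl(-c(n/d^2)^{1/4}\bigr).
\]
\end{proposition}

\subsection{Filtrations}
A \emph{filtration} of a finite-dimensional vector space $V$ is an increasing chain of subspaces $(F_w)_{w\in\Z}$ with $F_w=0$ for $w<0$. It is \emph{exhaustive} if $F_w=V$ for large $w$. Any two exhaustive filtrations have a common \emph{adapted basis}, that is, a basis containing a basis of every member of either chain. We filter a tensor product by adding degrees. Its graded space is then the tensor product of the graded spaces $\bigoplus_wF_w/F_{w-1}$ of the factors.

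Let $J\ge1$, and let $A$ be a linear map with $AF_w\subset F_{w+J}$ for all $w$. Its \emph{symbol} is the induced map of degree $J$ on the graded space.

\begin{lemma}\label{lem:rank}
Suppose that $AF_w\subset F_{w+J}$ and $BF_w\subset F_{w+J-1}$ for all $w$. Then for every $m\ge0$,
\begin{equation}\label{eq:symbol}
\rk(A+B)\ge\sum_{w=0}^m\bigl(\dim(F_{w+J-1}+AF_w)-\dim F_{w+J-1}\bigr).
\end{equation}
If $F_m=V$, the right side is the rank of the symbol of $A$.
\end{lemma}

\begin{proof}
The $w$th term is the rank of $A:F_w/F_{w-1}\to F_{w+J}/F_{w+J-1}$, which gives the last assertion. Since $(A+B)F_{w-1}\subset F_{w+J-1}$, the space $(A+B)F_w/(A+B)F_{w-1}$ maps onto $(F_{w+J-1}+AF_w)/F_{w+J-1}$. Sum over $w$.
\end{proof}

\subsection{Jordan blocks}
Work over a field $\K$ of characteristic $p$. Let $\cJ_i$ be an $i$-dimensional space with a nilpotent operator having one Jordan block. On a tensor product we let the operators act by their sum. The following calculation is standard.

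\begin{lemma}\label{lem:jordan}
For $\ell\ge0$, the kernel of the operator on $\cJ_2^{\otimes\ell}$ has dimension at most $2^\ell\bigl(1/p+\sqrt p\cos^\ell(\pi/p)\bigr)$.
\end{lemma}

\begin{proof}
The space $\cJ_i\otimes\cJ_2$ is $\K[x,y]/(x^i,y^2)$ with the operator $z=x+y$. The cokernel of $z$ has dimension at most $2$, so there are at most two blocks. Also $z^i=ix^{i-1}y$ and $z^{i+1}=0$. Hence $\cJ_i\otimes\cJ_2=\cJ_{i-1}\oplus\cJ_{i+1}$ for $1\le i<p$, and $\cJ_p\otimes\cJ_2=\cJ_p\oplus\cJ_p$.

So all blocks of $\cJ_2^{\otimes\ell}$ have size at most $p$, and at most $2^\ell/p$ have size $p$. The others correspond to the walks of length $\ell$ starting at $1$ in the path graph on $[p-1]$. The adjacency matrix of this graph has norm $2\cos(\pi/p)$, so there are at most $\sqrt p\,(2\cos(\pi/p))^\ell$ such walks.
\end{proof}

\section{Estimates for the sign character}\label{sec:sign}

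Let $K$ be even. Let $\K$ be a field of characteristic $p$ containing elements $\theta_1,\dots,\theta_K$ that are algebraically independent over $\F_p$. Let $V$ be the space of functions from the symmetric group $S_K$ to $\K$. Define $h,\eta_1,\dots,\eta_K\in V$ by
\[
h(\sigma)=\sgn\sigma,\qquad \eta_j(\sigma)=\theta_{\sigma(j)}.
\]
Let $F_w$ be the span of the monomials $\eta^x=\prod_j\eta_j^{x_j}$ with $0\le x_j\le w$ for all $j$. We show that multiplication by $h$ moves this filtration by a distance of order $\sqrt K$.

A \emph{descent} of $\pi\in S_K$ is an index $i$ with $\pi(i)>\pi(i+1)$. Let $\des\pi$ be the number of descents, and $\odes\pi$ the number of odd descents.

\begin{lemma}\label{lem:descents}
We have $F_{K-1}=V$, and for every $w$,
\begin{align}
\dim F_w&\le\#\{\pi:\des\pi\le w\},\label{eq:upper}\\
\dim(F_w+hF_w)&\ge2\,\#\{\pi:\des\pi\le w,\ \odes\pi<K/4\}.\label{eq:lower}
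\end{align}
\end{lemma}

\begin{proof}
Let $R=\bigoplus_wR_w$ be the Segre coordinate ring of $(\mathbb P^1)^K$ over $\K$. Thus $R_w$ is the space of polynomials in $K$ variables of degree at most $w$ in each. This is a normal affine semigroup ring of dimension $K+1$, so it is Cohen--Macaulay by Hochster's theorem \cite{Hoc}. By Euler's identity its Hilbert series is
\[
\sum_{w\ge0}(w+1)^Kz^w=(1-z)^{-K-1}\sum_{\pi\in S_K}z^{\des\pi}.
\]
The elementary symmetric polynomials $e_0,\dots,e_K\in R_1$ have no common zero on $(\mathbb P^1)^K$, since they are the coefficients of a product of $K$ nonzero binary linear forms. Hence $e_0$ and the elements $\ell_j=e_j-e_j(\theta)e_0$, for $j\in[K]$, form a system of parameters, and $\ell_1,\dots,\ell_K$ is a regular sequence. The ring $R/(\ell_1,\dots,\ell_K)$ therefore has Hilbert series $(1-z)^{-1}\sum_\pi z^{\des\pi}$. Each $\ell_j$ vanishes at every permutation of $(\theta_1,\dots,\theta_K)$, so $F_w$ is a quotient of the degree $w$ part of this ring. This proves \eqref{eq:upper}.

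For $S\subset[K]$ and $\pi\in S_K$, put
\[
y_S=\frac{\prod_{j\in S}\eta_j}{\theta_1\cdots\theta_{|S|}}\in F_1,\qquad v_\pi=\prod_{i\text{ a descent of }\pi}y_{\pi([i])}\in F_{\des\pi}.
\]
Substitute $\theta_i=s^i$, where $s$ is an indeterminate. Then $y_S(\sigma)$ becomes a nonnegative power of $s$, and the exponent is zero exactly when $\sigma(S)=\{1,\dots,|S|\}$. Now set $s=0$. The function $v_\pi$ becomes an $\F_p$-valued function $\bar v_\pi$, and $\bar v_\pi(\tau^{-1})$ is the indicator of the event
\[
\tau([i])=\pi([i])\quad\text{for all descents $i$ of $\pi$.}
\]
A minor that is nonzero after these substitutions was nonzero before them. So it suffices to check linear independence after the substitutions.

Since $\pi$ increases between consecutive descents, it is the lexicographically least $\tau$ satisfying the displayed condition. The matrix $(\bar v_\pi(\tau^{-1}))$ is therefore unitriangular. So the $\bar v_\pi$ are independent, and $F_{K-1}=V$.

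Let $C\cong(\Z/2\Z)^{K/2}$ be generated by the transpositions $(2j-1,\,2j)$. Fix $\tau$ and let $\xi$ vary in $C$. The set $\tau\xi([i])$ is constant if $i$ is even, and depends on one coordinate of $\xi$ if $i$ is odd. Let $U$ be the span of the $\bar v_\pi$ with $\odes\pi<K/4$. As $p$ is odd, the characters of $C$ form a basis of the functions $C\to\F_p$. For $u\in U$, the function $\xi\mapsto u((\tau\xi)^{-1})$ is a combination of characters involving fewer than $K/4$ coordinates. The sign character involves all $K/2$ coordinates, so the corresponding function for $hu$ is a combination of characters involving more than $K/4$ coordinates. Hence $U\cap hU=0$. The functions $v_\pi$ and $hv_\pi$ with $\odes\pi<K/4$ are thus jointly independent, which gives \eqref{eq:lower}.
\end{proof}

To get a large enough constant we use four copies of $S_K$. Let $\tilde V=V^{\otimes4}$ be the space of functions on $S_K^4$, where each copy has its own algebraically independent $\theta$'s. Let $\tilde F$ be the tensor product filtration, and let $\tilde h$ be the product of the four signs. For $J\ge1$ define
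\begin{equation}\label{eq:Fprime}
F'_w=\tilde F_w+\tilde h\tilde F_{w-J}.
\end{equation}
Then $\tilde hF'_w\subset F'_{w+J}$. Let $N$ be the symbol of multiplication by $\tilde h$ for this filtration. Since $\tilde h^2=1$, we have $N^2=0$.

\begin{lemma}\label{lem:block}
There is an absolute constant $K_0$ such that $\rk N\ge\frac16\dim\tilde V$ for every even $K\ge\max(K_0,10^6J^2)$.
\end{lemma}

\begin{proof}
Take a basis of $V$ adapted to $F$ and $hF$. For a basis vector $v$, let $a(v)$ and $b(v)$ be the least indices with $v\in F_{a(v)}$ and $v\in hF_{b(v)}$. Call $a(v)-b(v)$ the \emph{jump} of $v$. The joint distribution of $a(v)$ and $b(v)$ is determined by the numbers $\dim(F_i\cap hF_j)$. Multiplication by $h$ shows that these are symmetric in $i$ and $j$. So the jump of a random basis vector is symmetrically distributed.

For uniform $\pi\in S_K$, the indicators of descents form a stationary $1$-dependent sequence with mean $1/2$, variance $1/4$ and adjacent covariance $-1/12$. By the central limit theorem for such sequences \cite{HR}, the vector
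\[
K^{-1/2}\bigl(\des\pi-K/2,\ \odes\pi-K/4\bigr)
\]
converges in law to a centred Gaussian with variances $1/12$ and $1/8$ and covariance $1/24$. The correlation is $1/\sqrt6$. As $J\le\sqrt K/1000$, Lemma \ref{lem:descents} gives, for large $K$,
\begin{align*}
\dim(F_{K/2}+hF_{K/2})&\ge\Bigl(\frac12+\frac1\pi\arcsin\frac1{\sqrt6}-o(1)\Bigr)K!\ge0.63\,K!,\\
\dim F_{K/2+J}&\le0.505\,K!.
\end{align*}
The number of basis vectors with $b(v)\le K/2$ and $a(v)>K/2+J$ is
\[
\dim(F_{K/2+J}+hF_{K/2})-\dim F_{K/2+J}\ge K!/8.
\]
By symmetry, the jump has absolute value at least $J$ with probability at least $1/4$.

The tensor basis of $\tilde V$ is adapted to $\tilde F$ and $\tilde h\tilde F$, and the jump of a random member is a sum of four independent symmetric jumps. If one summand has absolute value at least $J$, then so does the sum, for at least one choice of the sign of that summand. Hence the sum is at least $J$ with probability at least $\frac14(1-(3/4)^4)>\frac16$.

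Finally, the $w$th term in formula \eqref{eq:symbol} for $\rk N$ is
\[
\dim(\tilde F_{w+J-1}+\tilde h\tilde F_w)-\dim(\tilde F_{w+J-1}+\tilde h\tilde F_{w-1}).
\]
This counts the basis vectors with $b(v)=w$ and $a(v)\ge w+J$. So $\rk N$ is the number of basis vectors of $\tilde V$ with jump at least $J$.
\end{proof}

\section{Exponential sum estimates}\label{sec:exp}

Given $d,k\ge1$, put $J=4kd+1$. Let $K$ be the least even integer with $K\ge\max(K_0,10^6J^2)$, and put
\begin{equation}\label{eq:params}
m=4kK\ll k^3d^2,\qquad L=\lceil2k+3\log m\rceil.
\end{equation}
Let $I$ be a set of size $m$. Divide it into $4k$ \emph{junctions} of size $K$, and group the junctions into $k$ \emph{blocks} of four. Let $W\cong S_K^{4k}$ be the group of permutations of $I$ preserving every junction. Let $h_b(\sigma)$ be the sign of $\sigma\in W$ on the $b$th block, so that $\sgn=h_1\cdots h_k$.

Let $\rho$ be any permutation of $I$, and let $q_i\ge q^L$, for $i\in I$, be powers of $q$. For $\sigma\in W$ put
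\begin{equation}\label{eq:T}
T_\sigma=\bigl\{\theta\in\Fb^{\,I}:\ \theta_i^{q_i}=\theta_{\sigma\rho(i)}\text{ for all }i\in I\bigr\}.
\end{equation}
Solving along each cycle of $\sigma\rho$ shows that $T_\sigma$ has exactly $T=\prod_iq_i$ points. Call a monomial $\theta^a$ \emph{reduced} if $0\le a_i<q_i$ for all $i$. The equations in \eqref{eq:T} lower the total degree of any other monomial. So the $T$ reduced monomials span the $\Fb$-valued functions on $T_\sigma$, and hence form a basis.

\begin{proposition}\label{prop:core}
Let $G\in\Fq[\theta_i:i\in I]$ have degree at most $dq_i$ in each $\theta_i$. Suppose that $G$ takes only the values $0$ and $1$ on each $T_\sigma$. Reading these values as integers, we have
\[
\E_{\sigma\in W}\sgn(\sigma)\,\E_{\theta\in T_\sigma}G(\theta)\ll e^{-ck}.
\]
\end{proposition}

\begin{proof}
Let $\cT=\{(\sigma,\theta):\sigma\in W,\ \theta\in T_\sigma\}$. Fix $a_1,\dots,a_k\in\F_p^\times$ and put
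\[
A=\sum_{b=1}^ka_bh_b,\qquad\gamma=\frac{2+\cos(\pi/p)}3.
\]
We show that the $\F_p$-valued function $A+G$ is very evenly distributed on $\cT$.

\smallskip
\emph{Step 1: generic $\theta$.}
Let $\K=\Fb(\theta_i:i\in I)$ be the field of rational functions. As before, define $\eta_j\in\K^W$ by $\eta_j(\sigma)=\theta_{\sigma(j)}$. For $x\in\Z_{\ge0}^I$, let $|x|$ be the sum, over the junctions, of the largest coordinate of $x$ in the junction. Put
\[
\cU_w=\Bigl\{\eta^x\prod_{b\in S}h_b:\ S\subset[k],\ |x|+J|S|\le w\Bigr\},
\]
and let $\cF_w$ be the $\K$-span of $\cU_w$. This is the tensor product of the filtrations \eqref{eq:Fprime} of the $k$ blocks, and $\cF_m=\K^W$. The symbol of multiplication by $A$ is $\sum_ba_bN_b$, where $N_b$ acts on the $b$th factor.

The graded space of each block is a sum of copies of $\cJ_1$ and $\cJ_2$. By Lemma \ref{lem:block}, the copies of $\cJ_2$ make up a fraction $\beta\ge1/3$ of the dimension. In the tensor product, the copies of $\cJ_2^{\otimes\ell}$ make up a fraction $\binom k\ell\beta^\ell(1-\beta)^{k-\ell}$. By Lemma \ref{lem:jordan}, the kernel of the symbol has relative dimension at most
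\[
\frac1p+\sqrt p\,\bigl(1-\beta+\beta\cos(\pi/p)\bigr)^k\le\frac1p+\sqrt p\,\gamma^k.
\]
Therefore
\begin{equation}\label{eq:generic}
\sum_{w=0}^m\bigl(\dim(\cF_{w+J-1}+A\cF_w)-\dim\cF_{w+J-1}\bigr)\ge\Bigl(1-\frac1p-\sqrt p\,\gamma^k\Bigr)|W|.
\end{equation}

\smallskip
\emph{Step 2: passing to $\cT$.}
Let $\cU\subset\K^W$ be a set of vectors whose entries are polynomials of degree at most $2m$ in each variable. Such a vector defines a function on $\cT$, by evaluating its $\sigma$th entry at $\theta$. Let $\langle\cU\rangle$ be the $\Fb$-span of the functions $u\theta^a$ on $\cT$, where $u\in\cU$ and $\theta^a$ is reduced. If the $\K$-span of $\cU$ has dimension $r$, we claim that
\[
r\prod_i(q_i-2m)\le\dim\langle\cU\rangle\le r\prod_i(q_i+2m).
\]

For the lower bound, take $r$ members of $\cU$ that are independent over $\K$, and multiply them by the monomials with $a_i<q_i-2m$. The resulting vectors are independent over $\Fb$. Their entries involve only reduced monomials, so they remain independent as functions on $\cT$. For the upper bound, a vector in the $\K$-span of $\cU$ is determined by a fixed set of $r$ entries, and every entry of every $u\theta^a$ has degree less than $q_i+2m$ in $\theta_i$. This proves the claim. Since $q^{-L}\le e^{-2k}m^{-3}$, we get
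\begin{equation}\label{eq:transfer}
\dim\langle\cU\rangle=rT+O\bigl(|\cT|e^{-2k}/m\bigr).
\end{equation}

Put $\cR_w=\langle\cU_w\rangle$. This is a filtration of the functions on $\cT$, and $A\cR_w\subset\cR_{w+J}$. If $\theta^a$ is reduced, every monomial of $G\theta^a$ has degree less than $(d+1)q_i$ in $\theta_i$. On $\cT$ we have $\theta_i^{q_i}=\eta_{\rho(i)}$. So such a monomial equals $\theta^{a'}\eta^x$ on $\cT$, with $\theta^{a'}$ reduced and all $x_j\le d$. As $|x|\le4kd=J-1$, it follows that
\[
(G-y)\cR_w\subset\cR_{w+J-1}\qquad(y\in\F_p).
\]

Apply Lemma \ref{lem:rank} to the filtration $\cR$, with $B$ equal to multiplication by $G-y$. For $w\le m$, the estimate \eqref{eq:transfer} applies to $\cU_{w+J-1}$ and to $\cU_{w+J-1}\cup A\cU_w$. Together with \eqref{eq:generic} and $e^{-2}<\gamma$, it shows that multiplication by $A+G-y$ has rank at least $(1-1/p-O(\gamma^k))|\cT|$.

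This rank is the number of points of $\cT$ at which $A+G\ne y$. So each of the $p$ values of $A+G$ has frequency at most $1/p+O(\gamma^k)$. The frequencies sum to $1$, so each equals $1/p+O(\gamma^k)$, and
\begin{equation}\label{eq:equid}
\E_{\cT}\,e_p\Bigl(G+\sum_ba_bh_b\Bigr)\ll\gamma^k.
\end{equation}

\smallskip
\emph{Step 3: from sums of signs to their product.}
Let $a$ be whichever of $(p\pm1)/4$ is an integer, and put $\lambda=\sin(2\pi a/p)=\cos(\pi/2p)$. For $h=\pm1$ we have
\[
h=\frac{e_p(ah)-e_p(-ah)}{2i\lambda}.
\]
Insert this for each $h_b$, expand the product, and apply \eqref{eq:equid} to the $2^k$ terms. This gives $\E_\cT\sgn(\sigma)e_p(G)\ll(\gamma/\lambda)^k$. Now $\gamma=(1+2\lambda^2)/3$, which is less than $\lambda$ because $1/2<\lambda<1$. Finally, $e_p(G)=1+(e_p(1)-1)G$, and $\sgn$ has mean zero on $\cT$. The proposition follows.
\end{proof}

\section{Cutting the Frobenius orbits}\label{sec:cut}

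\begin{proof}[Proof of Proposition \ref{prop:main}]
Put $H=(n/d^2)^{1/4}$. Since $\nor{\sM_\Omega}\le1$ and we may take $c\le1$, we can assume that $H\ge\log d$ and that $H$ exceeds any given constant. Take $k=\lfloor c_1H\rfloor\ge1$, where $c_1\le1$ is a small absolute constant, and define $m$ and $L$ by \eqref{eq:params}. Then $L\ll H$ and $mL\ll c_1^3H^4d^2=c_1^3n$. Fix $c_1$ so that $32mL\le n$.

Fix an ordered set $B\subset\Omega$ of size $2m$. For $\pi\in\Sym(\Omega)$ and $i\in B$, let $\ell_i(\pi)$ be the least $\ell\ge1$ with $\pi^\ell(i)\in B$. Call $i$ \emph{short} if $\ell_i(\pi)<L$, and \emph{long} otherwise.

We first show that for uniform $\pi$ there are rarely $m$ short points. Given $m$ points of $B$, reveal their trajectories one after another, stopping each after $L-1$ steps or when it enters $B$. Every step reveals a new value of $\pi$, which is uniform among at least $n-mL\ge n/2$ unused values. So, given the earlier trajectories, each point is short with probability at most $4mL/n\le1/8$. The probability that at least $m$ points are short is therefore at most $\binom{2m}m8^{-m}\le2^{-m}$. We discard these $\pi$, at an acceptable cost.

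For each remaining $\pi$, let $I=I(\pi)$ consist of the first $m$ long points. Divide $I$ into junctions and blocks according to the order of $B$, and let $W$ be the corresponding group, acting trivially outside $I$. Replacing $\pi$ by $\sigma\pi$, with $\sigma$ supported on $B$, does not change any $\ell_i$. So the set of $\pi$ with a given $I(\pi)$ is a union of cosets $W\pi$. On such a coset, $(-1)^{\cyc(\sigma\pi)}=(-1)^{\cyc\pi}\sgn\sigma$. It therefore suffices to prove that
\begin{equation}\label{eq:coset}
\nor{\E_{\sigma\in W}\sgn(\sigma)\sP_{\sigma\pi}}\ll e^{-ck}.
\end{equation}

For $i\in I$, let $\rho(i)$ be the first point of $I$ among $\pi(i),\pi^2(i),\dots$. The \emph{arc} of $i$ is the sequence $i,\pi(i),\dots$, stopped just before this return. Let $n_i\ge L$ be its total weight, and put $q_i=q^{n_i}$. The cycles of $\sigma\pi$ that avoid $I$ are those of $\pi$. They contribute to $\sP_{\sigma\pi}$ a probability measure $\nu$ that is independent of $\sigma$. The other cycles are obtained by joining the arcs along the cycles of $\sigma\rho$.

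Define $T_\sigma$ by \eqref{eq:T}, and put $f_\theta=\prod_{i\in I}c_{n_i}(\theta_i)$. Let $(i_1,\dots,i_r)$ be a cycle of $\sigma\rho$, and put $n'=n_{i_1}+\dots+n_{i_r}$. On $T_\sigma$, the coordinate $\theta_{i_1}$ ranges freely over $\F_{q^{n'}}$ and determines $\theta_{i_2},\dots,\theta_{i_r}$. Moreover
\[
c_{n_{i_1}}(\theta_{i_1})\cdots c_{n_{i_r}}(\theta_{i_r})=c_{n'}(\theta_{i_1}).
\]
Hence $f_\theta\in\Fq[t]$ for $\theta\in T_\sigma$, and $\sP_{\sigma\pi}=\nu\cdot\E_{\theta\in T_\sigma}[f_\theta]$.

By \eqref{eq:ideal} we may drop the factor $\nu$ from \eqref{eq:coset}. Given a test of degree $d$, substitute the coefficients of $f_\theta$ into a polynomial of degree at most $d$ representing it. The result $G(\theta)$ has degree at most $dq_i$ in $\theta_i$, and takes only the values $0$ and $1$ on every $T_\sigma$. So \eqref{eq:coset} follows from Proposition \ref{prop:core}.
\end{proof}

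Theorem \ref{thm:mu} is the case in which all weights equal $1$. For Corollary \ref{cor:pnt}, the identity $\Lambda=\mu*\deg$ gives
\[
q^{-n}\sum_{f\in A_n}\bigl(\Lambda(f)-\Lambda_D^\sharp(f)\bigr)[f]=\sum_{D\le i\le n}(n-i)\sM_i\sU_{n-i}.
\]
By \eqref{eq:ideal} and Proposition \ref{prop:main}, the right side has seminorm $O(n^2\varepsilon(D))$.

\section{Factorisation types}\label{sec:types}

For $a,b\ge1$ put $\sX_{a,b}=\sP_a\sP_b-\sP_{a+b}$. We show that a test cannot detect the merging of two large prime factors into one.

\begin{proposition}\label{prop:merge}
If $a,b\ge w$ and $1\le d\le w^{1/52}$, then $\nor{\sX_{a,b}}\ll\exp(-cw^{1/104})$.
\end{proposition}

\begin{proof}
We may assume that $w$ is large. We first obtain a family of relations among the $\sX$'s, and then invert them.

\smallskip
\emph{Step 1: the relations.}
Let $\Omega$ consist of $j$ points of weight $1$ and two marked points of weights $a',b'\ge1$. In a permutation of $\Omega$, the marked points are followed by strings of $s'$ and $s$ unmarked points respectively, before a marked point is next reached. The remaining $i=j-s-s'$ points are permuted among themselves. There are $j!/i!$ choices for the strings, and the signed sum over permutations of the remaining points is $i!\,\sM_i$. The marked points lie either in two cycles or in one. Hence
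\[
(j+1)(j+2)\sM_\Omega=\sum_{i+s+s'=j}\sM_i\sX_{a'+s',\,b'+s}.
\]
By Proposition \ref{prop:main},
\begin{equation}\label{eq:relation}
\Bigl\lVert\sum_{i+s+s'=j}\sM_i\sX_{a'+s',\,b'+s}\Bigr\rVert\ll(j+1)^2\varepsilon(j).
\end{equation}

\smallskip
\emph{Step 2: a Banach algebra.}
Put $D=\lceil w^{1/13}\rceil$ and $\delta=c_2D^{-12}$, where $c_2$ is a small absolute constant. Let $r=e^{-3\delta}$. Complete $\C[M]$ in the norm $\sum_fe^{\delta\deg f}|\nu(f)|$. Consider the functions with values in this completion that are continuous on the annulus $e^{-\delta}\le|z|\le e^\delta$ and holomorphic inside it. With the supremum norm $\nor\cdot_*$, they form a commutative Banach algebra $\mathcal A$. Each $\Xi\in\mathcal A$ has a Laurent expansion $\sum_{f,s}\Xi_{f,s}[f]z^s$. Cauchy's inequality gives $\sum_fe^{\delta\deg f}|\Xi_{f,s}|\le e^{-\delta|s|}\nor\Xi_*$, so
\begin{equation}\label{eq:cauchy}
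\sum_{f,s}e^{\delta(\deg f+|s|)/2}|\Xi_{f,s}|\ll\delta^{-1}\nor\Xi_* .
\end{equation}

Let $E_j=\sum\sM_iz^s$, summed over $i,s\ge0$ with $i+s\le j$. Then $\nor{E_j}_*\le(j+1)^2e^{\delta j}$. The elements
\[
E=\sum_{j\ge0}r^jE_j=\frac{\sM(r)}{(1-r)(1-rz)},\qquad
E'=\sum_{j\ge0}r^jz^{-j}E_j=\frac{\sM(r/z)}{(1-r)(1-r/z)}
\]
have norm $O(\delta^{-3})$. By \eqref{eq:euler}, the inverse of $EE'$ is
\[
Z=(1-r)^2(1-rz)(1-r/z)\exp\Bigl(\sum_{m\ge1}\frac{r^m(1+z^{-m})}m\,\sP_m\Bigr).
\]

We bound $Z$ by a positivity argument of the kind used for classical zero-free regions. Let $\zeta=z/|z|$. From $|1+\zeta^{m}|\le\frac12(1+|1+\zeta^m|^2)$ we get, on the annulus,
\[
e^{\delta m}|1+z^{-m}|\le|1+\zeta^{-m}|+2(e^{2\delta m}-1)\le\tfrac32+\operatorname{Re}\zeta^m+2(e^{2\delta m}-1).
\]
Multiply by $r^m/m$ and sum over $m$. The last term contributes
\[
2\log\frac{1-e^{-3\delta}}{1-e^{-\delta}}\le2\log3.
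\]
Since $\sP_m$ is a probability measure, the exponential in $Z$ has norm at most $9(1-r)^{-3/2}|1-r\zeta|^{-1}$ at the point $z$. Also $|1-r/z|\le2$ and $|1-rz|\le|1-r\zeta|+O(\delta)\ll|1-r\zeta|$. Hence $\nor Z_*\ll\delta^{1/2}$.

Let $\bar E$ and $\bar E'$ be the partial sums of $E$ and $E'$ over $j<D$. Each has norm at most $D^3$. So $Y=Z\bar E\bar E'$ has norm $O(\delta^{1/2}D^6)$, which is at most $1/2$ if $c_2$ is small. Now
\[
1-Y=Z\bigl((E-\bar E)E'+\bar E(E'-\bar E')\bigr).
\]
Dividing by $1-Y$, we obtain the convergent expansion
\begin{equation}\label{eq:bezout}
1=\sum_{j\ge D}C_jE_j,\qquad C_j=\frac{r^jZ(E'+z^{-j}\bar E)}{1-Y},\qquad\nor{C_j}_*\ll\delta^{-3}e^{-2\delta j}.
\end{equation}

\smallskip
\emph{Step 3: evaluation at a test.}
Fix a test $g$ of degree $d$ on $A_{a+b}$. Define
\[
\Phi([f]z^s)=\bigl([f]\,\sX_{a-\deg f-s,\,b+s}\bigr)(g)\qquad\text{if }\deg f+|s|<w,
\]
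and $\Phi([f]z^s)=0$ otherwise. These values have modulus at most $1$. By \eqref{eq:cauchy}, applying $\Phi$ termwise to Laurent expansions defines a bounded linear functional on $\mathcal A$. We have $\Phi(1)=\sX_{a,b}(g)$.

Suppose that $\deg f+|s|+j<w$. Then $\Phi([f]z^sE_j)$ is the value at $g$ of $[f]$ times the sum in \eqref{eq:relation}, with $a'=a-\deg f-s-j\ge1$ and $b'=b+s\ge1$. So it is $O((j+1)^2\varepsilon(j))$. In every case its modulus is at most $(j+1)^2$. Hence, for $j\ge D$ and all $f$ and $s$,
\[
\Phi([f]z^sE_j)\ll(j+1)^2\bigl(\varepsilon(D)+e^{-\delta w/2}\bigr)e^{\delta(\deg f+|s|+j)/2}.
\]
Applying $\Phi$ to \eqref{eq:bezout} and using \eqref{eq:cauchy}, we find that
\[
\sX_{a,b}(g)\ll\delta^{-4}\bigl(\varepsilon(D)+e^{-\delta w/2}\bigr)\sum_{j\ge D}(j+1)^2e^{-\delta j}\ll\delta^{-7}\bigl(\varepsilon(D)+e^{-\delta w/2}\bigr).
\]
Here $\delta w\gg w^{1/13}$ and $(D/d^2)^{1/4}\ge w^{1/104}$, while $d\delta^{-7}$ is bounded by a fixed power of $w$. This completes the proof.
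\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:types}]
We may assume that $w$ is large and that $n\le\exp(w^\kappa)$, as otherwise the claim is trivial. The tests making up $F(Q)$ then have degree at most $(q-1)w^\kappa\le w^{1/52}$. Write $\tau=(n_1,\dots,n_\ell)$. We have
\[
\sP_{n_1}\cdots\sP_{n_\ell}-\sP_n=\sum_{i=2}^\ell\sX_{n_1+\dots+n_{i-1},\,n_i}\,\sP_{n_{i+1}}\cdots\sP_{n_\ell}.
\]
By Proposition \ref{prop:merge} and \eqref{eq:ideal}, this has seminorm $O(n\exp(-w^\kappa))$.

It remains to compare $\sP_{n_1}\cdots\sP_{n_\ell}$ with the uniform measure on $A_\tau$. Both are constant on the set of squarefree members of $A_\tau$. Both also give that set mass $1-O(n^2q^{-w/2})$. Indeed, $\sP_m$ gives mass $O(q^{-m/2})$ to the proper prime powers, and there are $\gg q^{m/2}$ primes of degree $m$, so a repeated factor has probability $O(n^2q^{-w/2})$ under either measure. The two measures therefore differ by $O(n^2q^{-w/2})$ in $\nor\cdot_1$, which is $O(n\exp(-w^\kappa))$. The same applies to the partition $(n)$, and the theorem follows.
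\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:circ}]
We use the approximation theorem of Razborov \cite{Raz} and Smolensky \cite{Smo}. For a circuit of the stated type with depth $h$ and size $S$, and any $0<\epsilon<1/2$, it provides a random polynomial over $\F_p$ of degree $O_{p,h}(\log^h(S/\epsilon))$ that agrees with the circuit on each Boolean input with probability at least $1-\epsilon$.

Take $c_h=\kappa/(4h)$ and $\epsilon=\exp(-n^{c_h})$. Each input bit has degree $q-1$ in the coefficients of $f$. We thus get a random $Q$ of degree $O_{q,h}(n^{\kappa/4})$ such that, for every $f$, we have $\Gamma(f)=1_{Q(f)=1}$ with probability at least $1-\epsilon$. Apply Theorem \ref{thm:mu}, and Theorem \ref{thm:types} with $w=\sqrt n$, and average over $Q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} P.-Y. Bienvenu and T. H. L\^e, \emph{Linear and quadratic uniformity of the M\"obius function over $\Fq[t]$}, Mathematika \textbf{65} (2019), 505--529.

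\bibitem{CHLLTV} E. Chattopadhyay, P. Hatami, C. H. Lee, S. Lovett, A. Tal and E. Viola, \emph{Exponential correlation bounds for polynomials}, arXiv:2609.28839.

\bibitem{GS} A. M. Garsia and D. Stanton, \emph{Group actions on Stanley--Reisner rings and invariants of permutation groups}, Adv. Math. \textbf{51} (1984), 107--201.

\bibitem{Gre} B. Green, \emph{On (not) computing the M\"obius function using bounded depth circuits}, Combin. Probab. Comput. \textbf{21} (2012), 942--951.

\bibitem{Hoc} M. Hochster, \emph{Rings of invariants of tori, Cohen--Macaulay rings generated by monomials, and polytopes}, Ann. of Math. \textbf{96} (1972), 318--337.

\bibitem{HR} W. Hoeffding and H. Robbins, \emph{The central limit theorem for dependent random variables}, Duke Math. J. \textbf{15} (1948), 773--780.

\bibitem{KKV} G. Kalai, M. Kumar and B. L. Volk, \emph{M\"obius-pseudorandomness for algebraic circuits}, arXiv:2611.21201.

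\bibitem{Kop} S. Kopparty, \emph{On the complexity of powering in finite fields}, Proc. 43rd ACM Symposium on Theory of Computing (2011), 489--498.

\bibitem{Mei} T. Meilin, \emph{Orthogonality of the M\"obius function to polynomials with applications to linear equations in primes over $\F_p[x]$}, arXiv:2402.02480.

\bibitem{MR} L. Mili\'cevi\'c and \v Z. Ran\dj elovi\'c, \emph{M\"obius function is strongly orthogonal to polynomial phases over $\F_p[t]$}, arXiv:2512.17633.

\bibitem{Por} S. Porritt, \emph{A note on exponential-M\"obius sums over $\Fq[t]$}, Finite Fields Appl. \textbf{51} (2018), 298--305.

\bibitem{Raz} A. A. Razborov, \emph{Lower bounds on the size of bounded depth circuits over a complete basis with logical addition}, Math. Notes \textbf{41} (1987), 333--338.

\bibitem{Smo} R. Smolensky, \emph{Algebraic methods in the theory of lower bounds for Boolean circuit complexity}, Proc. 19th ACM Symposium on Theory of Computing (1987), 77--82.

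\end{thebibliography}

\end{document}
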